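# Deterministic Edge Connectivity with O(n) Cut Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds a minimum cut of an $n$-vertex simple graph with $O(n)$ cut queries. This matches the known lower bound and improves the previous deterministic bound of $\tilde O(n^{3/2})$. We also find a spanning forest deterministically with $O(n)$ queries, improving $O(n\log n/\log\log n)$. Hence the deterministic cut-query complexity of both connectivity and edge connectivity is $\Theta(n)$.

## 1. Introduction

Let $G=(V,E)$ be an unknown simple graph on a known set of $n$ vertices. A *cut query* names a set $S\subseteq V$ and returns the number $\partial(S)$ of edges leaving $S$. The *edge connectivity* of $G$ is the minimum of $\partial(S)$ over $\emptyset\ne S\ne V$. Computing it is a basic case of symmetric submodular function minimization.

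### Previous results

Rubinstein, Schramm and Weinberg [15] gave a randomized algorithm with $\tilde O(n)$ queries. Apers, Efron, Gawrychowski, Lee, Mukhopadhyay and Nanongkai [2] improved this to $O(n)$. Both algorithms may err. The deterministic bounds were polynomially larger.

| Deterministic algorithm | Cut queries |
|---|---|
| Grebinski and Kucherov [6], by learning the graph | $O(n^2/\log n)$ |
| Anand, Saranurak and Wang [1] | $\tilde O(n^{5/3})$ |
| Preprint [16] of October 2026; [17] for weighted graphs | $\tilde O(n^{3/2})$ |
| **This paper** | $O(n)$ |

Even for deciding connectivity, the best deterministic bound was $O(n\log n/\log\log n)$, due to Liao and Chakrabarty [12].

Both problems require $\Omega(n)$ deterministic queries [8]. Indeed, connectivity has deterministic communication complexity $\Omega(n\log n)$ [7], and two players can answer a cut query with $O(\log n)$ bits. Anand, Saranurak and Wang [1] asked whether the bound for minimum cut can be raised to $\omega(n)$, which would separate deterministic from randomized algorithms, or whether $O(n)$ queries suffice. We answer this question.

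### New results

**Theorem A.** *A deterministic algorithm computes the edge connectivity and a minimum cut of any simple graph with $O(n)$ cut queries. The answers to these queries determine all minimum cuts.*

**Theorem B.** *A deterministic algorithm finds a spanning forest of any simple graph with $O(n)$ cut queries.*

Both bounds are optimal. They count queries only, and the algorithms decode some answers by exhaustive search. A polynomial-time version of Theorem A finds a minimum cut with $O(n\log n)$ queries (Section 6). We do not optimize constants.

### Ideas and credit

Our starting point is the compression that Lampis and Vasilakis [11], following Bonamy et al. [3], use in their lower bounds for bounded-degree problems. They colour a conflict graph so that checks of one colour do not interfere. They then replace those checks by a *detecting family* [13] of degree counts, which saves a logarithmic factor.

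We use these two steps in an algorithm. We colour many edge searches so that searches of one colour do not interfere, and answer them together with a detecting family. The conflict graph is unknown here, but edge counts suffice to colour it. This lowers the cost of finding an edge from $O(\log n)$ queries to $O(1)$ on average. Detecting families have been used for graph queries before [2, 4, 6], and Lemma 2 below is of a known type.

The second ingredient shows that finding $O(n)$ edges is enough. As in Kawarabayashi and Thorup [9], we contract the graph to about $n/d_{\min}$ vertices, where $d_{\min}$ is the minimum degree. We build the contraction from a set $H$ of $O(n)$ edges. It nearly preserves every small cut that contains few edges of $H$. We repeat this a constant number of times with disjoint sets $H$, so each minimum cut is nearly preserved at least once. We also use the sparse certificates of Nagamochi and Ibaraki [14], and a pairing step like that of the Boyer–Moore majority algorithm [10].

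### Conventions

We assume that $n$ exceeds a suitable absolute constant, and put
$$\rho=\lceil n^{1/1000}\rceil .$$
We write $d(v)$ for the degree of $v$, and $\partial_H(S)$ for the number of edges of $H$ leaving $S$. A set *separates* two vertices if it contains exactly one of them.

An *arc* is an ordered pair $(u,v)$ with $uv\in E$; its *tail* is $u$. Let $e(A,B)$ be the number of arcs in $A\times B$. We first query all degrees. For disjoint $X,Y$,
$$2e(X,Y)=\partial(X)+\partial(Y)-\partial(X\cup Y),\qquad e(X,X)=\sum_{v\in X}d(v)-\partial(X).$$
Thus $e(A,B)$ costs $O(1)$ cut queries for arbitrary $A,B$.

For a matrix $M$, a *rectangle query* returns the sum $M(A,B)$ of the entries in $A\times B$. Every matrix we query is obtained from the adjacency matrix by deleting known ones, taking submatrices, transposing, and summing groups of rows or columns. A rectangle query therefore costs $O(1)$ cut queries, and from now on "query" means rectangle query. All matrices have at most $n$ rows and $n$ columns.

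## 2. Detecting families and parallel search

We need detecting families that tolerate noise.

**Lemma 1.** *For every $k\ge1$ and $\tau>0$ there is a family of $O(k+\rho)$ rectangles with the following property. Let $Q$ be a nonzero integer matrix with at most $k$ nonzero entries, each of absolute value in $[\tau,n^2]$. Then $|Q(A,B)|\ge\tau/4$ for some rectangle $A\times B$ of the family.*

*Proof.* We use Erdős's form of the Littlewood–Offord inequality [5]. If a real vector $x$ has at least $j\ge1$ entries of absolute value at least $t$, and $x(A)$ is its sum over a uniformly random set of coordinates, then
$$\Pr\big[\,|x(A)|<t/2\,\big]\le\min(1/2,\;j^{-1/2}).\tag{1}$$

Call a matrix or vector *admissible* if it satisfies the hypothesis on $Q$. At most $n^{5j}$ admissible matrices have at most $j$ nonzero entries, and likewise for vectors. Put $L=n^{1/3000}$ and $m=10^6(k+\rho)$. Choose $A_1,B_1,\dots,A_m,B_m$ independently and uniformly.

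First consider an admissible matrix with fewer than $L^2$ nonzero entries. Two applications of (1) show that each $A_i\times B_i$ works for it with probability at least $1/4$. So the family fails for some such matrix with probability at most $n^{5L^2}(3/4)^m=o(1)$.

Next, we claim that with probability $1-o(1)$ every admissible vector $x$ has $|x(A_i)|\ge\tau/2$ for at least $m/4$ indices $i$. There are two cases.

- At most $n^{5L}$ such vectors have fewer than $L$ nonzero entries. By (1) and Hoeffding's inequality, each fails with probability at most $e^{-m/8}$.
- There are at most $n^{5k}$ others. By (1), each fails with probability at most $2^mL^{-3m/8}$.

A union bound proves the claim.

Fix sets $A_i$ satisfying the claim, and let $Q$ be admissible with at least $L$ nonzero columns. By averaging, there are at least $m/8$ indices $i$ for which at least $L/8$ columns $x$ of $Q$ have $|x(A_i)|\ge\tau/2$. By (1), the probability over the $B_i$ that all these indices fail is at most $(L/8)^{-m/16}$. This is $o(n^{-5k})$, so a union bound covers all such $Q$.

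Matrices with at least $L$ nonzero rows are handled symmetrically. Every matrix with at least $L^2$ nonzero entries is of one of these two kinds. ∎

Such a family can be found by exhaustive search without any queries.

**Lemma 2.**

*(a) A matrix with entries in $\{0,\dots,n^2\}$ and an unknown number $p$ of nonzero entries can be learned with $O(p+\rho)$ queries.*

*(b) In a 0/1 matrix we can find $r$ ones, or all ones if there are fewer, with $O(r+\rho)$ queries.*

*Proof.* (a) For $k=\rho,2\rho,4\rho,\dots$, query the family of Lemma 1 with parameters $2k$ and $\tau=1$. At most one candidate with at most $k$ nonzero entries fits the answers. If there is one, check each of its nonzero entries and the total sum. By nonnegativity, it passes exactly when it is correct. We succeed once $k\ge p$.

(b) If there are at most $r$ ones, use (a). Otherwise find by binary search the shortest initial segment of entries, in row-major order, containing $r$ ones. It is a union of two rectangles. Apply (a) to each. ∎

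The next lemma is the colouring step. We write $A_{<j}=\bigcup_{i<j}A_i$.

**Lemma 3.** *Let $M$ be a 0/1 matrix and $L\ge2$ an integer. Let $A_1,\dots,A_g$ be disjoint row sets and $B_1,\dots,B_g$ disjoint column sets, each of size at most $L$. Suppose that for every $j$,*
$$M(A_j,B_{<j})+M(A_{<j},B_j)<L.\tag{2}$$
*In each cell $A_j\times B_j$, let an adaptive procedure read entries one at a time. If the procedures read $p$ distinct ones in total, they can all be simulated with $O(p+g\log L+L^3\rho)$ queries.*

*Proof.* We colour the cells in order with $L$ colours. When colouring cell $j$, let $c(I)$ be the left side of (2) restricted to earlier cells whose colour is in $I$. The function $c$ is additive, costs two queries to evaluate, and satisfies $c(\{1,\dots,L\})<L$. Repeatedly halve $I$ while keeping $c(I)<|I|$. This finds a colour $i$ with $c(\{i\})=0$, which we give to cell $j$.

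Now $M(A_j,B_{j'})=0$ for distinct cells of the same colour. Run the procedures of one colour in lockstep. In each step, every unfinished procedure requests one new entry. The submatrix on the requested rows and columns is zero outside the requested entries. Lemma 2(a) therefore answers all requests with $O(p'+\rho)$ queries, where $p'$ is the number of ones among them. There are $L$ colours and at most $L^2$ steps per colour. ∎

**Lemma 4.** *Let $M$ be a 0/1 matrix, $X_1,\dots,X_t$ disjoint row sets, and $Y_1,\dots,Y_t$ disjoint column sets, with $t\le n$. Call $i$ busy if $M$ has a one in a row of $X_i$ and a column outside $Y_i$. If $p$ indices are busy, we can find them, and such a one for each, with $O(p+n^{0.9})$ queries.*

*Proof.* First suppose that all $Y_i$ are empty. We prove the bound $O(p+n^{0.88})$ in three steps.

*Step 1: choose a nonzero row from each busy set.* At most $\sqrt n$ sets have more than $\sqrt n$ rows, and we handle these by binary search. For the other sets, do the following for $u=1,\dots,\lfloor\sqrt n\rfloor$. Take the $u$-th row of every set that has no chosen row yet, and learn the vector of their row sums by Lemma 2(a). Each nonzero entry gives a new chosen row. The total cost is $O(p+\rho\sqrt n)$. Let $A$ be the set of chosen rows.

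*Step 2: remove dense columns.* Put $s=\lceil n^{1/8}\rceil$, and split the columns into $g=O(n^{7/8})$ blocks $B_j$ of size at most $s$. For each $j$, repeat the following while $M(A,B_j)\ge s^2$. Query the columns of $B_j$ to find one with at least $s$ ones in $A$. Learn these ones and remove their rows from $A$.

Each repetition costs $O(1)$ per removed row, and we have found a one in each such row. Afterwards $M(A,B_j)<s^2$ for all $j$.

*Step 3: search in parallel.* For $j=1,\dots,g$, use Lemma 2(a) on row sums to learn the set $A_j$ of rows of $A\setminus A_{<j}$ with a one in $B_j$. This costs $O(p+g\rho)$ in total. The sets $A_j$ partition $A$, and
$$|A_j|<s^2,\qquad M(A_j,B_{<j})=0,\qquad M(A_{<j},B_j)<s^2 .$$
Apply Lemma 3 with $L=s^2$, scanning each row of each cell until its first one. This costs $O(p+g\log n+s^6\rho)$. All these bounds are $O(p+n^{0.88})$.

In the general case, label the columns of $Y_i$ by $i$ and all other columns by $0$. For each binary digit position and each $b\in\{0,1\}$, apply the special case to the sets $X_i$ not yet served whose index has digit $b$, and the columns whose label has digit $1-b$. Every busy index is served exactly once, and there are $O(\log n)$ calls. ∎

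**Corollary 5.** *Let $\mathcal P$ be a partition of $V$ into $q$ parts. We can find edges of $G$ forming a spanning forest of the contracted graph $G/\mathcal P$ with $O(q+n^{0.9}\log n)$ queries.*

*Proof.* Run Borůvka's algorithm. In each round, apply Lemma 4 with $X_i=Y_i$ the current components, and add a maximal acyclic subset of the edges found. The number of busy components at least halves in each round. ∎

The partition into singletons gives **Theorem B**.

## 3. Link structures

A *link structure of order $k$* consists of forests $F_1,\dots,F_k$ on a set of *terminals*. Their edges are called *links*, and the components of $F_k$ are called *classes*. Initially there are no links. We may add an isolated terminal at any time. We may also insert a link between terminals in different classes. It is placed in the first forest where it closes no cycle.

Terminals connected in $F_{j+1}$ are always connected in $F_j$. So the terminals of a class are connected in every forest. This gives three facts.

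- **(L1)** Given any $t$ current classes, at most $kt$ further links can be inserted among their terminals. In particular, a structure with $q$ terminals has at most $kq$ links.
- **(L2)** Inserting a link either leaves the classes unchanged or merges the two classes of its ends.
- **(L3)** A set that separates the ends of fewer than $k$ links splits no class.

**Lemma 6.** *Given a partition $\mathcal P$ of $V$ into $q$ parts and an integer $k\ge1$, we can find a coarsening $\mathcal Q$ of $\mathcal P$ with $O(n+kq)$ queries such that:*

1. *at most $kq$ edges join different parts of $\mathcal Q$, and we know all of them;*
2. *every union $S$ of parts of $\mathcal P$ with $\partial(S)<k$ is a union of parts of $\mathcal Q$.*

*Proof.* We build a link structure of order $k$ whose terminals are the parts and whose links are distinct edges of $G$. We ensure that every edge between different classes is a link. By (L1) and (L3), the classes then give $\mathcal Q$.

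If $k\le\rho$, let $F_j$ be a spanning forest of $(G-F_1-\dots-F_{j-1})/\mathcal P$, found by Corollary 5.

If $k>\rho$, treat the parts $X$ one at a time. By Lemma 2(b), find $k$ non-link edges from $X$ to the outside of its class, or all such edges if there are fewer. Insert them one by one, stopping early if two classes merge. Repeat until $X$ has no such edges left. Each repetition costs $O(k)$. It inserts $k$ links, merges two classes, or finishes $X$. So there are at most $3q$ repetitions. ∎

## 4. Proof of Theorem A

Put $\gamma=10^{-5}$. The following proposition is proved in Section 5.

**Proposition 7.** *Let $G$ be a simple graph, $\delta\ge10^5$ an integer, and $T_0$ a set containing every vertex of degree less than $\delta$. With $O(n+\delta|T_0|)$ queries we can compute*

- *a set $H$ of $O(n)$ edges of $G$, and*
- *a map $\phi:V\to V$ that fixes each vertex of $T_0$ and takes $O(n/\delta+|T_0|)$ values,*

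*with the following property. Call a set $S$ **light** if $\partial(S)\le2\delta$ and $\partial_H(S)\le\gamma\delta$. Call $v$ **misplaced** by $S$ if $S$ separates $v$ from $\phi(v)$. Then each light set misplaces at most $64$ vertices, of total degree at most $64\delta$.*

Put $\delta=\lceil d_{\min}/2\rceil$. If $\delta<10^5$, apply Lemma 6 to the singletons with $k=d_{\min}+1$. This determines all minimum cuts with $O(n)$ queries. Assume now that $\delta\ge10^5$.

**Algorithm.** For $j=1,\dots,2/\gamma$, perform these steps.

1. Let $G_j=G-H_1-\dots-H_{j-1}$, and let $T_0$ consist of the vertices that have lost more than half their edges. Apply Proposition 7 to $G_j$, obtaining $H_j$ and $\phi_j$.
2. Apply Lemma 6 in $G$ to the partition into fibres of $\phi_j$, with $k=131\delta$. Call the result $\mathcal Q_j$.
3. Call $v$ *loose* if at least $d(v)/4$ of its edges leave its part of $\mathcal Q_j$. Refine $\mathcal Q_j$ by making each loose vertex a singleton.
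4. Apply Lemma 6 in $G$ to the refined partition, with $k=2\delta+1$. Call the result $\mathcal R_j$.

We now know $\partial(S)$ whenever $S$ is a single vertex or a union of parts of some $\mathcal R_j$. Output a smallest cut among these, excluding $\emptyset$ and $V$.

**Cost.** There are $O(1)$ iterations and $O(n)$ removed edges. Hence $|T_0|=O(n/\delta)$, and every other vertex has degree at least $\delta$ in $G_j$. Steps 1 and 2 cost $O(n)$. Only $O(n)$ edges join different parts of $\mathcal Q_j$, and all are known. So we know the loose vertices, and there are $O(n/\delta)$ of them. Step 4 therefore also costs $O(n)$.

**Correctness.** Let $S$ be a minimum cut with at least two vertices on each side. We show that it is a union of parts of some $\mathcal R_j$.

We have $\partial(S)\le d_{\min}\le2\delta$, and the sets $H_j$ are disjoint. Thus $\partial_{H_j}(S)\le\gamma\delta$ for some $j$, and $S$ is light in that iteration. It misplaces at most $64$ vertices. They lie outside $T_0$, so their total degree in $G$ is at most $128\delta$.

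The set $S'=\phi_j^{-1}(S)$ differs from $S$ exactly in the misplaced vertices. Hence $\partial(S')\le130\delta$, and $S'$ is a union of parts of $\mathcal Q_j$.

Suppose a misplaced vertex $v$ is not loose. More than $3d(v)/4$ of its neighbours lie in its part, and $S$ separates $v$ from each of them that is not misplaced. So $v$ has more than $3d(v)/4-64>d(v)/2$ edges in the cut. Moving $v$ to the other side gives a smaller cut, a contradiction.

Thus every misplaced vertex is loose, and $S$ is a union of parts of the refined partition. By Lemma 6, it is a union of parts of $\mathcal R_j$. Every minimum cut is therefore among the cuts whose values we know. ∎

## 5. Proof of Proposition 7

### 5.1 The settling rule

We call $\phi(v)$ the *anchor* of $v$, and say that $v$ is *settled* once its anchor is chosen. Anchors never change. The set $H$ starts empty and grows. "Light" always refers to the final $H$.

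A set $U$ is *reliable* for a vertex $t$ if every light set separates at most $\delta/16$ vertices of $U$ from $t$. We first settle each vertex of $T_0$ with itself as anchor. After that we obey the following rule.

> A vertex $v$ receives anchor $t$ only if $t=v$, or if $e(v,U)\ge d(v)/8$ for some set $U$ reliable for $t$.

Under this rule, a vertex misplaced by a light set has at least $d(v)/8-\delta/16\ge d(v)/16$ edges in the cut. The cut has at most $4\delta$ edge ends, and misplaced vertices have degree at least $\delta$. So as long as the rule has been obeyed, we have:

> **(∗)** Each light set misplaces at most $64$ settled vertices, of total degree at most $64\delta$.

It remains to settle every vertex within the stated bounds. Put
$$D=\max(\delta,\lceil n^{0.01}\rceil).$$

### 5.2 Vertices of degree at least D

We keep a link structure of order $\lfloor D/16\rfloor$, initially without terminals. We also keep a working copy $M$ of the adjacency matrix, from which arcs will be deleted.

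Each vertex may hold at most one *token*, issued by an adjacent terminal. The class of a token is the current class of its issuer. Put $r=\lfloor D/(200\rho)\rfloor$, and note that $r\ge\rho\log n$.

While unsettled vertices of degree at least $D$ remain, choose a set $Z$ of $\rho$ of them, or all if there are fewer. For each $z\in Z$, query the number $h_z$ of arcs of $M$ from $z$ to token holders, and the number to non-holders. Call $z$ *pure* if at least $h_z-2r$ of its arcs in $M$ go to holders of a single class. Perform the first applicable case.

1. **Some $z\in Z$ has lost at least $d(z)/4$ outgoing arcs.** Set $\phi(z)=z$.
2. **Some $z\in Z$ has at least $D/4$ arcs in $M$ to non-holders.** Find $\lceil D/4\rceil$ of these neighbours by Lemma 2(b). Make $z$ a terminal, issue a token to each of them, and set $\phi(z)=z$.
3. **Every $z\in Z$ is pure.** Anchor each $z$ at a terminal of the class that makes it pure.
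4. **Otherwise.** Find $z\in Z$ and $2r$ distinct arcs $(z,v_i),(z,v_i')$ of $M$, for $1\le i\le r$, such that $v_i$ and $v_i'$ hold tokens of different classes. For each $i$ in turn, link the two issuers, destroy the two tokens, and delete the two arcs. Stop early if two classes merge.

**Implementing Case 3.** If Cases 1 and 2 do not apply, then $h_z\ge d(z)/2\ge D/2$ for every $z\in Z$. Let $P$ be the matrix whose $(z,X)$ entry counts the arcs of $M$ from $z$ to holders of class $X$. For a map $f$ from $Z$ to the classes, let $P_f$ have entry $h_z$ at $(z,f(z))$ and zero elsewhere.

Query $P$ on the family of Lemma 1 with $k=2\rho$ and $\tau=D/2$. For $f\ne f'$, the sums of $P_f$ and $P_{f'}$ differ by at least $D/8$ on some rectangle. So at most one $P_f$ is within $D/50$ of all the answers.

If every $z$ is pure, with class $f(z)$, then the absolute values of the entries of $P-P_f$ sum to at most $4r\rho\le D/50$. In that case the answers identify $f$. We check a candidate $f$ by querying the entries $(z,f(z))$. Thus $O(\rho)$ queries decide whether Case 3 applies and, if it does, find the classes.

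**Implementing Case 4.** Order the classes. For each $z\in Z$, find by binary search the shortest prefix of classes receiving at least $r$ arcs from $z$. If fewer than $r$ arcs go to later classes, then the last class of the prefix makes $z$ pure.

Some $z$ is not pure. It therefore has at least $r$ arcs into its prefix and at least $r$ arcs to later classes. Find $r$ of each by Lemma 2(b). The cost is $O(\rho\log n+r)=O(r)$.

**Cost.** Suppose there are $p$ terminals and $\ell$ links at some moment. At least $pD/4$ tokens have been issued. Of these, $2\ell$ have been destroyed and at most $n$ are still held. By (L1), $\ell\le pD/16$. Therefore
$$pD/4\le n+2\ell\le n+pD/8,$$
which gives $p\le8n/D$ and $\ell\le n/2$.

At most $n$ arcs are deleted, so Case 1 occurs at most $4n/D$ times. Case 2 occurs at most $8n/D$ times. Each occurrence of either costs $O(D)$. Case 3 occurs at most $n/\rho+1$ times, at cost $O(\rho)$ each. Case 4 inserts $r$ links or merges two classes, so it occurs at most $n/(2r)+8n/D$ times, at cost $O(r)$ each.

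The total cost is $O(n)$, and at most $12n/D$ anchors are used.

**The settling rule holds.** Add to $H$ all edges along which tokens were issued and all edges of deleted arcs. These are $O(n)$ edges.

Each link corresponds to a walk $t,v_i,z,v_i',t'$ in $H$ between its ends. Each direction of an edge carries at most one token and is deleted at most once, and each token is used in at most one link. So an edge lies on at most four of these walks.

A light set thus separates the ends of at most $4\gamma\delta<\lfloor D/16\rfloor$ links. By (L3), it splits no class. At any moment it separates at most $2\gamma\delta$ holders from their issuers. Hence the holders of a class form a reliable set for every terminal of that class. In Case 3, $z$ has at least $h_z-2r\ge d(z)/8$ neighbours in this set.

If $D=\delta$, every vertex is now settled. **For the rest of the proof we assume $\delta<D=\lceil n^{0.01}\rceil$.** All unsettled vertices then have degree in $[\delta,D)$.

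### 5.3 Two subroutines for small degrees

A single neighbourhood may now be too small to pay for the additive term in Lemma 2, so we treat many vertices at once. The first subroutine joins vertices to a few terminals by short walks.

**Lemma 8.** *Let $R$ be a set of vertices of degree less than $D$. With $O(|R|+n^{0.1})$ queries we can find a set $W\subseteq R$, at most $120|R|/\delta$ terminals, and a walk of length at most three from each $w\in W$ to a terminal $t(w)$, such that:*

1. *each edge lies on at most six walks;*
2. *each vertex of $R$ has fewer than $\delta/20$ neighbours in $R\setminus W$.*

*Proof.* Put $\sigma=\delta/20$. Split $R$ into $\lceil|R|/D\rceil$ blocks of size at most $D$, and treat them in order. Let $B_j$ consist of the vertices of the $j$-th block with at least $\sigma$ neighbours in $R\setminus A_{<j}$. Let $A_j$ be the set of all their neighbours in $R\setminus A_{<j}$. By Lemma 2(a), finding $B_j$ and $A_j$ costs $O(D+|A_j|)$.

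Put $W=\bigcup_jA_j$. Each vertex of $R$ either had fewer than $\sigma$ remaining neighbours at its turn, or had all of them put into $W$. This proves property 2.

In each cell $A_j\times B_j$ of the adjacency matrix, run the following procedure. First, each $a\in A_j$ scans $B_j$ until it finds a neighbour, and is assigned to that neighbour. Let $\mu(b)$ be the number of vertices assigned to $b$. Vertices of $A_j$ may hold one token each, and start with none. Process each $b\in B_j$ once, as follows.

- If $\mu(b)\ge\sigma/2$, make $b$ a terminal.
- Otherwise scan the token holders until $\mu(b)$ neighbours of $b$ are found. If this succeeds, give each $a$ assigned to $b$ a different one of these neighbours, say $a'$. The walk of $a$ is $a,b,a',b'$, where $b'$ issued the token of $a'$. Destroy that token.
- If the scan fails, then $b$ has more than $\sigma/2$ neighbours in $A_j$ without tokens. Make $b$ a terminal, scan for $\lceil\sigma/2\rceil$ of these neighbours, and issue tokens to them.

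Whenever $b$ becomes a terminal, each $a$ assigned to it gets the walk $a,b$.

At most $|A_j|$ tokens are destroyed and at most $|A_j|$ remain, so at most $2|A_j|$ are issued. The first case creates at most $2|A_j|/\sigma$ terminals and the third at most $4|A_j|/\sigma$. Summing over the cells gives at most $120|R|/\delta$ terminals.

A matrix entry serves at most once as the first edge of a walk, once as the second, and once as the third. An edge corresponds to two entries, so property 1 follows.

The procedure reads at most $4|A_j|$ ones. We have $|B_j|\le D$ and $|A_j|\le D^2$, and all degrees in $R$ are below $D$. So Lemma 3 applies with $L=2D^3$, and runs all the procedures with $O(|R|+D^9\rho)=O(|R|+n^{0.1})$ queries. ∎

The second subroutine works in the following setting.

- There is a link structure of order $k\le70D$.
- There are vertex sets $W$ and $R$, and a 0/1 matrix $M$ of arcs from $W$ to $R$.
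- Each $w\in W$ has a terminal $t(w)$. The *class* of $w$, and of any arc with tail $w$, is the current class of $t(w)$.
- There is a capacity $c$. Either $c=\infty$, or $c$ is a positive integer and all vertices of $W$ have degree less than $D$.

A *pairing* takes two arcs $(w,v),(w',v)$ of different classes, inserts the link $t(w)t(w')$, and deletes both arcs from $M$.

**Lemma 9.** *We can perform some number $\ell$ of pairings and discard at most $(|R|+2\ell)/c$ vertices of $W$, using $O(|R|+\ell+n^{0.93})$ queries, so that:*

1. *each $w\in W$ is a tail in at most $c$ pairings;*
2. *for each $v\in R$ we know a list of at most two classes that covers all remaining arcs into $v$ from undiscarded vertices.*

*Proof.* We charge vertices of $W$ as described below, and discard a vertex as soon as it has $c$ charges.

*Stage 1.* Each $v\in R$ may have one incoming arc as its *mark*. Initially there are no marks. In each round, apply Lemma 4 with $X_i$ the undiscarded vertices of class $i$, and $Y_i$ the vertices whose mark has class $i$. If at most $n^{0.9}$ classes are busy, end the stage. Otherwise process the arcs $(w,v)$ found, one per busy class, in any order.

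- If $v$ has no mark, make $(w,v)$ its mark and charge $w$.
- If $v$ has a mark of another class, pair that mark with $(w,v)$, unmark $v$, and charge $w$.
- If $v$ has a mark of the same class, skip the arc.

Let $\ell_1$ be the number of pairings in this stage. At most $|R|+\ell_1$ marks are created, so there are at most $|R|+2\ell_1$ charges. The tail of every paired arc has been charged for that arc.

An arc can be skipped only if its class has merged with another during the current round. Indeed, $v$ had no mark of that class when the round began, and the round processes no other arc of that class. By (L2), at most $2\ell_1$ arcs are skipped in total.

Thus at most $|R|+4\ell_1$ arcs are processed. Each round except the last costs $O(1)$ per processed arc. The stage costs $O(|R|+\ell_1+n^{0.9})$.

*Stage 2.* Let $W^*$ be the set of undiscarded vertices in the classes that were busy when Stage 1 ended. Discarded vertices will leave $W^*$. Each $v\in R$ with an arc from $W^*$ keeps one such arc as its *pointer*. Lemma 4, applied to the transposed matrix with singleton row sets, finds the initial pointers with $O(|R|+n^{0.9})$ queries.

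While some arc $(w,v)$ from $W^*$ differs in class from the pointer of $v$, pair it with that pointer and charge both tails. To find such an arc, number the classes. For each binary digit and each value $b$, query the rows whose class has digit $b$ against the columns whose pointer's class has digit $1-b$. Then use binary search in a nonzero rectangle. This takes $O(\log n)$ queries.

After a pairing, we replace the pointer of $v$ and every pointer whose tail was just discarded. These are at most $2D+1$ pointers, and binary search replaces each or shows that no replacement exists. By (L1), this stage has at most $kn^{0.9}$ pairings. They cost $O(D^2n^{0.9}\log n)=O(n^{0.93})$ in total, and each creates two charges.

The bound on discarded vertices and property 1 follow from the charging. For property 2, take a remaining arc $(w,v)$ with $w$ undiscarded. If $w\in W^*$, the arc has the class of the pointer of $v$. Otherwise its class was not busy, so it has the class of the mark that $v$ had at the end of Stage 1. ∎

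### 5.4 Vertices of degree less than D

Put $q=|T_0|+612n/\delta$, and let $R$ be the current set of unsettled vertices. We run phases while $|R|\ge2240q$. In every phase $|R|\ge n/D\ge n^{0.93}$, so the additive terms in Lemmas 8 and 9 are $O(|R|)$.

At the start of a phase, use $|R|$ queries to find
$$I=\{v\in R: e(v,R)\ge d(v)/2\}.$$
The phase is *inner* if $|I|\ge|R|/2$, and *outer* otherwise. Within a phase, $R$ denotes the set at its start.

#### Inner phases

Apply Lemma 8. Its second property gives
$$|I\setminus W|\,\delta/2\le e(R\setminus W,R)\le|R|\,\delta/20,$$
so $|I\setminus W|\le|R|/10$.

Create a new link structure of order $\delta$ on the terminals of Lemma 8. Apply Lemma 9 to all arcs of $G$ from $W$ to $R$, with $c=2500$. By (L1), there are $\ell\le120|R|$ pairings. So at most $|R|/10$ vertices are discarded. Add the edges of the walks and of the paired arcs to $H$. These are $O(|R|)$ edges.

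For each class $X$, define
$$W_X=\{w\in W:t(w)\in X\},$$
$$U_X=\{v\in R: X\text{ is on the list of }v\text{ and }e(W_X,v)\ge\delta/100\}.$$
Anchor each $w\in W_X$ with $e(w,U_X)\ge d(w)/8$ at $t(w)$. Each list has at most two classes, so these tests take $O(|R|)$ queries, as does the whole phase.

*The settling rule holds.* A light set $S$ separates at most $6\gamma\delta$ vertices $w$ from $t(w)$. If it separates the ends of a link, then one of the two paired arcs crosses the cut or has such a vertex as its tail. So it separates the ends of at most
$$2\gamma\delta+6\gamma\delta c<\delta$$
links, and splits no class.

A vertex of $U_X$ on the side opposite to $X$ therefore has at least $\delta/100-6\gamma\delta\ge\delta/200$ edges in the cut. The cut has at most $4\delta$ edge ends, so there are at most $800\le\delta/16$ such vertices. Hence $U_X$ is reliable for every terminal of $X$.

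*Progress.* Call an arc $(w,v)$ of $G$ *bad* if $w\in W_X$ is undiscarded and $v\in R\setminus U_X$. Either such an arc was deleted in a pairing, or $X$ is on the list of $v$ and $e(W_X,v)<\delta/100$. The number of bad arcs is thus at most
$$240|R|+2|R|\,\delta/100\le|R|\,\delta/40 .$$
An undiscarded vertex of $I\cap W$ that stays unsettled is the tail of at least $\delta/4$ bad arcs. So there are at most $|R|/10$ such vertices. The phase therefore settles at least $|R|/2-3|R|/10=|R|/5$ vertices.

It follows that the sizes $|R|$ of the inner phases sum to at most $5n$. These phases add $O(n)$ edges to $H$ and use at most $600n/\delta$ anchors. Outer phases will create no new anchors. Including $T_0$ and the anchors of Section 5.2, there are therefore at most $q$ anchors throughout the phases.

#### Outer phases

All outer phases share one link structure of order $70\delta$, whose terminals are the anchors used so far. They also share one working copy of the adjacency matrix, so an arc is paired at most once over all outer phases. By (L1), these phases perform at most $70\delta q$ pairings in total.

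Let $W$ be the set of settled vertices, and put $t=\phi$ and $c=\infty$. Apply Lemma 9 to the undeleted arcs from $W$ to $R$. No vertex is discarded. Put $W_X=\{w\in W:\phi(w)\in X\}$. If the list of $v\in R$ contains a class $X$ with $e(v,W_X)\ge d(v)/8$, anchor $v$ at a terminal of $X$.

*The settling rule holds.* By induction, (∗) holds for the vertices settled before this phase. A light set separates the ends of a link only if one of the two paired arcs crosses the cut or has a misplaced tail. There are at most $4\delta$ arcs of the first kind and $64\delta$ of the second. Since $68\delta<70\delta$, the set splits no class.

By (∗), it then separates at most $64\le\delta/16$ vertices of $W_X$ from the terminals of $X$. So $W_X$ is reliable for those terminals.

*Progress.* A vertex $v\in R\setminus I$ has more than $d(v)/2$ neighbours in $W$. If it stays unsettled, its two listed classes account for fewer than $d(v)/4$ of them. Then more than $\delta/4$ arcs into $v$ have been deleted.

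At most $140\delta q$ arcs are deleted over all outer phases. So there are at most $560q\le|R|/4$ such vertices, and the phase settles at least $|R|/4$ vertices.

#### Conclusion

Every phase settles at least a fifth of $R$. The phases therefore cost
$$O\Big(\sum_{\text{phases}}|R|+\delta q\Big)=O(n+\delta|T_0|)$$
queries. When $|R|<2240q$, anchor each remaining vertex at itself.

The map $\phi$ takes $O(q)$ values, $H$ has $O(n)$ edges, and (∗) is the required property of light sets. This proves Proposition 7 and completes the proof of Theorem A. ∎

## 6. Running time and scope

The only steps not implemented in polynomial time are the construction and decoding of the families in Lemma 1. They are used in two places: Lemma 2(a), and the purity test in Section 5.2.

In Lemma 2(a), we can instead find each nonzero entry by binary search. In the purity test, we can find the class of the median arc of each row by binary search and test that class. This works because the class that makes a vertex pure receives a strict majority of its $h_z$ arcs. Each replacement costs at most a factor $O(\log n)$ in queries. The final step is a minimum-cut computation in each of $O(1)$ known multigraphs. Hence a minimum cut can be found **deterministically in polynomial time with $O(n\log n)$ cut queries**.

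Our proofs use that the graph is simple, and they do not improve the bound of [17] for weighted graphs. We also leave open whether $O(n)$ queries and polynomial time can be achieved together.
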